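# The distribution of twisted scalar curvature in a polarised Kähler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dervan proved that a twisted cscK metric forces twisted K-semistability, and uniform twisted K-stability when the twist is ample. For every polarised manifold and every semipositive twist, we determine the closure of the set of all distributions of twisted scalar curvature in the class. This closure is convex, and it is cut out by one linear inequality for each test configuration. It follows that twisted K-semistability is equivalent to the existence of metrics whose twisted scalar curvature is uniformly close to a constant. We also obtain the sharp algebraic lower bound for the twisted $L^p$ Calabi functional for every $1\le p\le\infty$.

## 1. Introduction

### 1.1 Setting

Let $X$ be a connected projective manifold of dimension $n\geq 1$, let $L$ be an ample line bundle, and put $V=L^n$. Let $\alpha\ge0$ be a smooth closed $(1,1)$-form whose class is a real combination of first Chern classes of line bundles. In [Der] one has $[\alpha]=2c_1(T)$. The untwisted case is $\alpha=0$.

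We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\operatorname{Ric}\omega=-dd^c\log\omega^n$. For a Kähler form $\omega\in c_1(L)$ put
$$s_\alpha(\omega)=\operatorname{tr}_\omega(\operatorname{Ric}\omega-\alpha)-\bar s_\alpha,\qquad \bar s_\alpha=-nV^{-1}(K_X+[\alpha])\cdot L^{n-1}.$$
Thus $\omega$ is twisted cscK exactly when $s_\alpha(\omega)=0$. Norms of $s_\alpha(\omega)$ are taken with respect to the probability measure $\omega^n/V$.

The **curvature profile** $\sigma(\omega)$ is the nondecreasing function on $[0,1]$ with the same distribution as $s_\alpha(\omega)$. It has mean zero, and it is continuous because $X$ is connected.

For $1\le p<\infty$, let $\mathcal C_p$ be the cone of nondecreasing functions of mean zero in $L^p(0,1)$. Let $\mathcal C_\infty$ be the cone of *continuous* nondecreasing functions of mean zero on $[0,1]$, with the sup norm.

Test configurations $(\mathcal X,\mathcal L)$ are normal, with $\mathcal L$ a relatively ample $\mathbb Q$-line bundle and general fibre $(X,L)$. Up to fixed positive factors, Dervan's twisted Donaldson–Futaki invariant and minimum norm are
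$$\mathrm{DF}_\alpha(\mathcal X)=\frac1V\Big((K_{\bar{\mathcal X}/\mathbb P^1}+[\alpha])\cdot\bar{\mathcal L}^n+\frac{\bar s_\alpha}{n+1}\bar{\mathcal L}^{n+1}\Big),\qquad 
\|\mathcal X\|_m=\frac1V\Big(L\cdot\bar{\mathcal L}^n-\frac n{n+1}\bar{\mathcal L}^{n+1}\Big).$$
Bars denote compactification over $\mathbb P^1$, and classes on $X$ are pulled back to a model dominating $\bar{\mathcal X}$ and $X\times\mathbb P^1$.

Twisted K-semistability means $\mathrm{DF}_\alpha\ge0$. Uniform twisted K-stability means $\mathrm{DF}_\alpha\ge\delta\|\cdot\|_m$ for some $\delta>0$. Dervan also asks that $T$ extend to $\mathcal X$. We drop this requirement, since the invariant does not involve the extension and every test configuration can be approximated by ones to which $T$ extends [Der, §3.1].

Let $Q_{\mathcal X}$ be the nondecreasing function on $(0,1)$ whose distribution is the Duistermaat–Heckman measure of $(\mathcal X,\mathcal L)$, that is, the limit distribution of the normalised weights on $H^0(\mathcal X_0,k\mathcal L_0)$. This function is bounded. Denote its infimum, mean and supremum by $\lambda_{\min}$, $\bar\lambda$ and $\lambda_{\max}$. Signs are as in [BHJ], so that $\bar\lambda=\bar{\mathcal L}^{n+1}/((n+1)V)$.

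### 1.2 Previous results

The main theorem of [Der] states that a twisted cscK metric implies twisted K-semistability, and uniform twisted K-stability if $\alpha>0$. Its proof extends Donaldson's lower bound for the Calabi functional [Don]. The strongest later results known to me are the following.

* **Existence.** Chen–Cheng [CC] proved that coercivity of the twisted K-energy gives a twisted cscK metric. Following C. Li [Li1], Boucksom–Jonsson [BJ3] and Darvas–Zhang [DZ] proved versions of the Yau–Tian–Donaldson conjecture. Trusiani [Tru] proved the version with uniform K-stability.
* **The $L^2$ norm, for $\alpha=0$.** Xia [Xia] proved a weak form of Donaldson's conjecture that the lower bound in [Don] is sharp. Hisamoto [Hi2] recently proved the conjecture for K-unstable manifolds. H. Li and Wang [LW] showed that K-semistability gives metrics of arbitrarily small Calabi energy.
* **Other norms.** Algebraic lower bounds for $L^p$ norms are in [Don, Hi1]. Sha [Sha] characterised positive scalar curvature, and the associated threshold, in non-Archimedean terms. Tian–Zhang [TZ] constructed metrics with scalar curvature uniformly close to a constant on a particular K-semistable fivefold. They also showed that K-semistability does not imply a lower bound for the K-energy.

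### 1.3 Results

**Theorem A.** *Let $1\le p\le\infty$ and let $G\subset\mathcal C_p$ be a nonempty convex set. The following are equivalent.*

(a) $\inf\{\|\sigma(\omega)-g\|_{p}:\ \omega\in c_1(L)\text{ Kähler},\ g\in G\}=0$.

(b) *Every test configuration satisfies* $\ \mathrm{DF}_\alpha(\mathcal X)+\sup_{g\in G}\int_0^1g\,Q_{\mathcal X}\,dx\ge0$.

*In particular, the closure in $\mathcal C_p$ of the set of curvature profiles is the convex set*
$$\Big\{g\in\mathcal C_p:\ \int_0^1g\,Q_{\mathcal X}\,dx\ge-\mathrm{DF}_\alpha(\mathcal X)\ \text{ for all }(\mathcal X,\mathcal L)\Big\}.$$

Under a uniform inequality the profile is attained exactly.

**Theorem B.** *Let $g\in\mathcal C_\infty$ and $\delta>0$. Suppose that $\mathrm{DF}_\alpha(\mathcal X)+\int_0^1 gQ_{\mathcal X}\ge\delta\|\mathcal X\|_m$ for all test configurations. Then $c_1(L)$ contains a Kähler metric, with potential in $W^{4,r}$ for all $r<\infty$, for which $s_\alpha$ is continuous and has profile exactly $g$. If $g=0$, the metric can be taken smooth.*

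**Corollary C.** *Let $1\le p\le\infty$ and $1/p+1/q=1$. With suprema over the test configurations for which $Q_{\mathcal X}$ is nonconstant,*
$$\inf_\omega\|s_\alpha(\omega)\|_{L^p}=\sup_{\mathcal X}\frac{(-\mathrm{DF}_\alpha(\mathcal X))_+}{\min_{c\in\mathbb R}\|Q_{\mathcal X}-c\|_{L^q}},\tag{C1}$$
$$\inf_\omega\,\max_X s_\alpha(\omega)=\sup_{\mathcal X}\frac{(-\mathrm{DF}_\alpha(\mathcal X))_+}{\bar\lambda-\lambda_{\min}},\tag{C2}$$
$$\inf_\omega\,\max_X\,(-s_\alpha(\omega))=\sup_{\mathcal X}\frac{(-\mathrm{DF}_\alpha(\mathcal X))_+}{\lambda_{\max}-\bar\lambda}.\tag{C3}$$

For example, (C2) with $\alpha=0$ decides algebraically whether $c_1(L)$ contains a metric of negative scalar curvature. The next corollary turns both parts of Dervan's theorem into equivalences.

**Corollary D.**

(i) *$(X,L,\alpha)$ is twisted K-semistable if and only if there are Kähler metrics $\omega_j\in c_1(L)$ with $s_\alpha(\omega_j)\to0$ uniformly. It is also equivalent to ask only that $\|s_\alpha(\omega_j)\|_{L^1}\to0$.*

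(ii) *If $\alpha>0$, the following are equivalent:*

1. *there is a twisted cscK metric in $c_1(L)$;*
2. *some Kähler form $\omega\in c_1(L)$ satisfies $\alpha>n\,|\min_Xs_\alpha(\omega)|\,\omega$;*
3. *$(X,L,\alpha)$ is uniformly twisted K-stable.*

**What is new.** To my knowledge the following are new even for $\alpha=0$: Theorem A, Theorem B for $g\neq0$, formula (C1) for $p\ne2$, formula (C2), and the uniform convergence in D(i).

For $\alpha=0$, formula (C1) with $p=2$ is the result of [Hi2, LW], and (C3) with $\bar s_0>0$ is essentially that of [Sha]. The case $g=0$ of Theorem B gives the twisted Yau–Tian–Donaldson conjecture of [Der]. That case can also be assembled from [CC, Li1, Tru], and I do not claim it as new.

Theorem A is an infinite-dimensional analogue of the convexity of moment polytopes [Kir]. For a finite-dimensional duality resembling Corollary C, see [Hir].

**Method.** We solve an equation $s_\alpha(\omega_u)=f(u)$. The function $f(u)$ has nearly the desired distribution, and it is arranged on $X$ in nearly the same order as the terminal velocity of the geodesic from $0$ to $u$. Convexity of the K-energy then bounds the entropy of all solutions. We build $f$ with a partition of unity on the space of potentials. It is therefore bounded by construction, and the Chen–Cheng estimates apply directly.

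Leray–Schauder degree and the auxiliary twist $\operatorname{Ric}\omega_0+\Lambda\omega_0$ also appear in [Hi2], for a different equation. Section 5 uses the log discrepancy envelopes of Darvas–Zhang [DZ] and the discrepancy estimate of Trusiani and Boucksom [Tru].

## 2. Preliminaries

Sections 2–4 use no algebraicity. They hold for any Kähler class and any smooth closed $\alpha\ge0$ on a connected compact Kähler manifold.

### 2.1 Rearrangements

For an integrable function $f$ on a probability space, let $f^*$ be its nondecreasing rearrangement on $(0,1)$. The map $f\mapsto f^*$ preserves order and does not increase $L^p$ distances. If $f$ is bounded, the Hardy–Littlewood inequality gives $\int fh\le\int_0^1f^*h^*$.

For nondecreasing $g,Q\in L^1(0,1)$ define
$$\langle g,Q\rangle=\iint_{y<z}(g(z)-g(y))(Q(z)-Q(y))\,dy\,dz\in[0,\infty].$$
This equals $\int gQ$ if $\int g=0$ and one of the two functions is bounded. By Fatou's lemma it is jointly lower semicontinuous for $L^1$ convergence. Writing $g(z)-g(y)$ as an integral of the positive measure $dg$ gives
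$$\langle g,Q\rangle=\int_{(0,1)}\Phi_Q\,dg,\qquad \Phi_Q(x):=\int_x^1Q-(1-x)\int_0^1Q.\tag{2.1}$$
For $G\subset\mathcal C_1$ put $N_G(Q)=\sup_{g\in G}\langle g,Q\rangle$. This is nonnegative and positively homogeneous in $Q$.

### 2.2 Analytic results used

Fix a Kähler form $\omega_0$ in the class. Put $\omega_u=\omega_0+dd^cu$, $\mu_u=\omega_u^n/V$ and $\Delta_u=\operatorname{tr}_{\omega_u}dd^c$. Let $\mathcal H$ be the space of smooth Kähler potentials and $(\mathcal E^1,d_1)$ its completion. Let $E$ be the Monge–Ampère energy, with $E(0)=0$, and let $\mathrm{Ent}(u)\ge0$ be the entropy of $\mu_u$ relative to $\mu_0$.

**(F1)** [Dar, BDL1] The energy is increasing and continuous along decreasing sequences. It satisfies
$$\int(u-w)\,d\mu_u\le E(u)-E(w)\le\int(u-w)\,d\mu_w.\tag{2.2}$$
One has $d_1(u,w)=E(u)+E(w)-2E(P(u,w))$, where $P(u,w)\in\mathcal E^1$ is the largest $\omega_0$-psh function below $u$ and $w$.

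The geodesic between two points of $\mathcal E^1$ is the largest subgeodesic with boundary values below them. It is pointwise convex in time and has constant $d_1$-speed, and $E$ is affine along it. It depends monotonically on its endpoints, and continuously along decreasing or $d_1$-convergent sequences of endpoints.

**(F2)** [Ch, Ber, Dar] A geodesic $(u_t)_{0\le t\le1}$ with endpoints in $\mathcal H$ is $C^1$. The law of $\dot u_0$ under $\mu_{u_0}$ equals the law of $\dot u_1$ under $\mu_{u_1}$, and its mean is $E(u_1)-E(u_0)$.

**(F3)** [BB, BBEGZ, BDL1, BDL2] The twisted K-energy is defined by $M_\alpha(0)=0$ and $dM_\alpha|_u(h)=-\int h\,s_\alpha(\omega_u)\,d\mu_u$. It extends to $\mathcal E^1$ as $\mathrm{Ent}+R_\alpha$, where $R_\alpha$ is $d_1$-continuous and $|R_\alpha|\le C(1+d_1(0,\cdot))$. The extension is lower semicontinuous and convex along geodesics.

Every $u\in\mathcal E^1$ is a $d_1$-limit of potentials $u^j\in\mathcal H$ with $M_\alpha(u^j)\to M_\alpha(u)$. Sets on which $d_1(0,\cdot)$ and $\mathrm{Ent}$ are bounded are relatively compact. For a geodesic with endpoints in $\mathcal H$,
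$$M_\alpha(u_1)-M_\alpha(u_0)\ge-\int s_\alpha(\omega_{u_0})\,\dot u_0\,d\mu_{u_0}.\tag{2.3}$$

**(F4)** [CC; see §3 of arXiv:1801.00656] Let $u\in\mathcal H$ with $E(u)=0$, and put $F=\log(\omega_u^n/\omega_0^n)$. Suppose that
$$\Delta_uF=-f+\operatorname{tr}_{\omega_u}\eta$$
for a smooth function $f$ and a smooth closed real $(1,1)$-form $\eta$. Then, for each $r<\infty$, the norms $\|u\|_{W^{4,r}}$ and $\|F\|_{W^{2,r}}$ are bounded in terms of $r$, $(X,\omega_0)$, and upper bounds for $\|f\|_\infty$, $\|\eta\|_\infty$ and $\mathrm{Ent}(u)$. In particular $\omega_u\ge c\,\omega_0$ for some $c>0$ with the same dependence.

A *ray* is a geodesic $\ell:[0,\infty)\to\mathcal E^1$ with $\ell_0=0$. It is *normalised* if $E(\ell_t)=0$ and $d_1(0,\ell_t)=t$ for all $t$. Its slope is
$$M_\alpha^\infty(\ell)=\lim_{t\to\infty}M_\alpha(\ell_t)/t\in(-\infty,\infty].$$

## 3. Velocities of geodesics

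For $u\in\mathcal E^1$, let $(u_t)_{0\le t\le 1}$ be the geodesic from $0$ to $u$. Define
$$v(u)=\inf_{0<t<1}u_t/t=\lim_{t\to0}u_t/t,\qquad Q_u=v(u)^*,$$
where the rearrangement is taken with respect to $\mu_0$. Then $v$ is increasing in $u$, and $v(u_t)=t\,v(u)$. For a ray put $Q_\ell=Q_{\ell_1}$.

**Lemma 3.1.** *For $u,w\in\mathcal E^1$:*

(a) $\int v(u)\,d\mu_0=E(u)$;

(b) $\|v(u)-v(w)\|_{L^1(\mu_0)}\le d_1(u,w)$;

(c) $\operatorname{ess\,sup}v(u)=\sup_Xu$.

*Proof.* (a) Take $u^j\in\mathcal H$ decreasing to $u$. Exchanging two infima shows that $v(u^j)$ decreases to $v(u)$. Apply (F2) and monotone convergence.

(b) By monotonicity, $|v(u)-v(w)|\le v(u)+v(w)-2v(P(u,w))$. Integrate and use (a).

(c) Since $u_t\le t\sup u$, we have $c:=\operatorname{ess\,sup}v(u)\le\sup u$. Put $w=P(u,c)$, and fix a point $x$ with $\tau:=v(u)(x)\in(-\infty,c]$.

By Kiselman's minimum principle, $\psi=\inf_{0<t<1}(u_t-t\tau)$ is $\omega_0$-psh, and $\psi(x)\ge0$. Letting $t\to0$ and $t\to1$ gives $\psi\le0$ and $\psi+\tau\le u$. Hence $\psi+\tau\le w$, and the subgeodesic $\psi+t\tau$ lies below $w_t$. Therefore $v(w)(x)\ge\tau=v(u)(x)$.

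This holds for almost every $x$, so $E(w)\ge E(u)$ by (a). Since $w\le u$, we get $d_1(u,w)=0$. Thus $u=w\le c$. ∎

In particular, if $\ell$ is a normalised ray, then $Q_\ell$ has mean zero and positive supremum, so it is nonconstant.

**Proposition 3.2.** *For every $w\in\mathcal H$ and every ray $\ell$,*
$$M_\alpha^\infty(\ell)+\langle\sigma(\omega_w),Q_\ell\rangle\ge0.$$

*Proof.* Write $\sigma=\sigma(\omega_w)$ and let $u\in\mathcal H$. The geodesics from $0$ to $u$ and from $w$ to $u$ differ by at most $(1-t)\|w\|_\infty$ at time $t$. So their terminal velocities differ by at most $\|w\|_\infty$. By (2.3), the Hardy–Littlewood inequality and (F2),
$$M_\alpha(u)-M_\alpha(w)\ge-\langle\sigma,Q_u\rangle-\|\sigma\|_1\|w\|_\infty.$$
By (F3) and Lemma 3.1(b), this extends to all $u\in\mathcal E^1$. Take $u=\ell_t$, divide by $t$, and let $t\to\infty$. ∎

Let $\mathcal U=\{u\in C^2(X):\omega_u>0\}$, with the $C^2$ topology. For $u\in\mathcal U$, the subgeodesics $-t\|u\|_\infty$ and $u-(1-t)\|u\|_\infty$ lie below $u_t$. By convexity, $u_t$ is then $\|u\|_\infty$-Lipschitz in $t$. Define the terminal velocity
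$$b(u)=\sup_{0<t<1}\frac{u-u_t}{1-t}=\lim_{t\to1}\frac{u-u_t}{1-t},\qquad |b(u)|\le\|u\|_\infty.$$
Let $q_u$ be its rearrangement with respect to $\mu_u$. By (F2), $q_u=Q_u$ when $u\in\mathcal H$.

**Lemma 3.3.** *The maps $b:\mathcal U\to L^1(\mu_0)$ and $q:\mathcal U\to L^1(0,1)$ are continuous.*

*Proof.* We first show that $\int b(u)\,d\mu_u=E(u)$ for $u\in\mathcal U$; compare [Dar, DNL]. Put $b_t=(u-u_t)/(1-t)$. Since $E(u_t)=tE(u)$, inequality (2.2) gives
$$\int b_t\,d\mu_u\le E(u)\le\int b_t\,d\mu_{u_t}\le\int b(u)\,d\mu_{u_t}.$$
As $t\to1$, the left side tends to $\int b(u)\,d\mu_u$.

Also $u_t\to u$ uniformly, so $\mu_{u_t}\to\mu_u$ weakly. Convexity of $M_\alpha$ bounds $\mathrm{Ent}(u_t)$. The densities of the $\mu_{u_t}$ are therefore uniformly integrable, and so converge weakly in $L^1$. Hence the right side also tends to $\int b(u)\,d\mu_u$. This proves the identity.

Now let $u^j\to u$ in $\mathcal U$. The geodesics converge uniformly, so $\liminf_j b(u^j)\ge b(u)$ pointwise. By dominated convergence, $(b(u)-b(u^j))_+\to0$ in $L^1$. The densities of $\mu_{u^j}$ converge uniformly, so
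$$\int b(u^j)\,d\mu_u=E(u^j)+o(1)\longrightarrow\int b(u)\,d\mu_u.$$
Together these give $b(u^j)\to b(u)$ in $L^1$.

It follows that the laws of $b(u^j)$ under $\mu_{u^j}$ converge weakly, with uniformly bounded supports. Hence $q_{u^j}\to q_u$ in $L^1$. ∎

## 4. Solving the curvature equation

In §§4.1–4.2, $K\subset\mathcal C_\infty$ is the convex hull of finitely many functions.

### 4.1 The right-hand side

We use the following standard selection principle. Let $Y$ be a metric space, and let $D_y$, for $y\in Y$, be nonempty convex subsets of a vector space. Suppose that $\{y:d\in D_y\}$ is open for every $d$. These open sets cover $Y$. A subordinate locally finite partition of unity $(\rho_i)$ then gives a selection $y\mapsto\sum_i\rho_i(y)d_i\in D_y$.

**Lemma 4.1.** *There is a continuous map $f_0:\mathcal U\to C^0(X)$ such that the rearrangement of $f_0(w)$ with respect to $\mu_w$ belongs to $K$ for all $w$, and which has the following property. For each $\varepsilon\in(0,1]$ there is a continuous map $f_\varepsilon:\mathcal U\to C^\infty(X)$ with*
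$$\int f_\varepsilon(w)\,d\mu_w=0,\qquad\|f_\varepsilon(w)-f_0(w)\|_\infty\le\varepsilon,\qquad\int f_\varepsilon(w)\,b(w)\,d\mu_w\ge N_K(q_w)-1.\tag{4.1}$$

*Proof.* Fix distinct points $x_0,x_1\in X$. Let $\mathcal A$ be the convex set of real-analytic functions $h:X\to\mathbb R$ with $h(x_1)>h(x_0)$. Real-analytic functions are dense in $C^0(X)$, by the Morrey–Grauert embedding theorem and Weierstrass approximation. So $\mathcal A$ is dense in $L^1$. Every $h\in\mathcal A$ is nonconstant, so its level sets have measure zero.

Put $C=1+\max_{g\in K}\|g\|_\infty$. For $w\in\mathcal U$, consider the pairs $(g,h)\in K\times\mathcal A$ satisfying
$$\langle g,q_w\rangle>N_K(q_w)-\tfrac14,\qquad\|h-b(w)\|_{L^1(\mu_w)}<\tfrac1{8C}.$$
They form a nonempty convex set. For fixed $(g,h)$, the conditions are open in $w$ by Lemma 3.3. The selection principle gives such a pair $(g_w,h_w)$ that depends continuously on $w$ in the sup norms.

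The distribution function $\Gamma_w(a)=\mu_w\{h_w\le a\}$ is continuous. Hence $U_w=\Gamma_w\circ h_w$ pushes $\mu_w$ forward to Lebesgue measure on $[0,1]$, and $h_w=h_w^*\circ U_w$ almost everywhere. Set
$$f_0(w)=g_w\circ U_w.$$
This is a continuous function with rearrangement $g_w\in K$. In particular it has mean zero.

If $w_j\to w$, the laws of $h_{w_j}$ under $\mu_{w_j}$ converge weakly to a law without atoms. Thus $\Gamma_{w_j}\to\Gamma_w$ uniformly, and $f_0$ is continuous. Moreover,
$$\int f_0(w)\,b(w)\,d\mu_w\ge\int f_0(w)\,h_w\,d\mu_w-\tfrac18=\langle g_w,h_w^*\rangle-\tfrac18\ge\langle g_w,q_w\rangle-\tfrac14\ge N_K(q_w)-\tfrac12 .$$

Apply the selection principle again, now to the sets of smooth functions $f$ with
$$\|f-f_0(w)\|_\infty<\frac{\varepsilon}{4(1+\|w\|_\infty)}.$$
Define $f_\varepsilon(w)$ by subtracting the $\mu_w$-mean from the selected function. This at most doubles its distance to $f_0(w)$. Since $|b(w)|\le\|w\|_\infty$, (4.1) follows. ∎

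### 4.2 The degree argument

Put
$$Z_K=\{u\in\mathcal H:\ E(u)=0,\ M_\alpha(u)+N_K(Q_u)\le1\}.$$

**Proposition 4.2.** *Suppose that $Z_K$ is $d_1$-bounded. Then for every $\varepsilon\in(0,1]$ there is $u^\varepsilon\in\mathcal H$ with*
$$s_\alpha(\omega_{u^\varepsilon})=f_\varepsilon(u^\varepsilon).$$
*The $u^\varepsilon$ are bounded in every $W^{4,r}$, $r<\infty$, and the forms $\omega_{u^\varepsilon}$ are uniformly positive, independently of $\varepsilon$.*

*Proof.* Fix $\varepsilon$. Choose $\Lambda>0$ with $\beta:=\operatorname{Ric}\omega_0+\Lambda\omega_0>0$. If $F=\log(\omega_u^n/\omega_0^n)$ up to a constant, then $s_\beta(\omega_u)=-\Delta_u(F-\Lambda u)$. Integrating this identity gives
$$M_\beta=\mathrm{Ent}+\Lambda(I-J)\ge\mathrm{Ent},\tag{4.2}$$
where $I$ and $J$ are Aubin's functionals.

*Step 1: two compact maps.* Let $\mathfrak B$ be the Banach space of $C^{4,1/2}$ functions with $\mu_0$-mean zero. By Yau's theorem [Yau], each $F\in\mathfrak B$ determines a unique Kähler potential $u=u_F\in C^{6,1/2}$ with
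$$E(u)=0,\qquad\mu_u=\frac{e^F\mu_0}{\int e^Fd\mu_0}.$$
The map $F\mapsto u_F$ is continuous. By the a priori estimates, it sends bounded sets to bounded sets on which $\omega_u$ is uniformly positive. Such sets are relatively compact in $\mathcal U$, so $f_\varepsilon$ is bounded on them in every $C^k$.

Define $T_0(F)=\Lambda(u-\int u\,d\mu_0)$. Define $T_1(F)\in\mathfrak B$ by
$$\Delta_uT_1(F)=\operatorname{tr}_{\omega_u}(\operatorname{Ric}\omega_0-\alpha)-\bar s_\alpha-f_\varepsilon(u).$$
This is solvable because the right side has $\mu_u$-mean zero. By the Schauder estimates, $T_0$ and $T_1$ are continuous and send bounded sets to bounded subsets of $C^{6,1/2}$. They are therefore compact maps of $\mathfrak B$.

For $\tau\in[0,1]$ put $T_\tau=(1-\tau)T_0+\tau T_1$ and $\alpha_\tau=(1-\tau)\beta+\tau\alpha\ge0$. A fixed point $F$ of $T_\tau$ is smooth by elliptic regularity, and it satisfies
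$$\Delta_uF=\operatorname{tr}_{\omega_u}(\operatorname{Ric}\omega_0-\alpha_\tau)-\bar s_{\alpha_\tau}-\tau f_\varepsilon(u).\tag{4.3}$$
Since $\operatorname{Ric}\omega_u=\operatorname{Ric}\omega_0-dd^cF$, this says that $s_{\alpha_\tau}(\omega_u)=\tau f_\varepsilon(u)$.

*Step 2: bounds for fixed points.* Apply (2.3), with twist $\alpha_\tau$, to the geodesic from $u$ to $0$. Its initial velocity is $-b(u)$. By (4.1),
$$-M_{\alpha_\tau}(u)\ge\tau\int f_\varepsilon(u)\,b(u)\,d\mu_u\ge\tau\big(N_K(Q_u)-1\big).$$
Equivalently,
$$(1-\tau)M_\beta(u)+\tau\big(M_\alpha(u)+N_K(Q_u)\big)\le\tau\le1.$$
So either $M_\beta(u)\le1$ or $u\in Z_K$. In the first case $\mathrm{Ent}(u)\le1$, by (4.2). In the second case $d_1(0,u)$ is bounded and $M_\alpha(u)\le1$, so (F3) bounds the entropy.

We also have $\|f_\varepsilon(u)\|_\infty\le1+\max_K\|g\|_\infty$. Applying (F4) to (4.3) bounds $u$ in $W^{4,r}$ and $F$ in $W^{2,r}$, and gives $\omega_u\ge c\,\omega_0$. These bounds are independent of $\tau$ and $\varepsilon$.

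All these potentials therefore lie in a compact subset of $\mathcal U$. For our fixed $\varepsilon$, the functions $f_\varepsilon(u)$ are thus bounded in every $C^k$. The Schauder estimates for (4.3) bound $F$ in $C^{3,1/2}$. The Monge–Ampère equation then bounds $u$ in $C^{5,1/2}$, and (4.3) bounds $F$ in $C^{5,1/2}$. Hence the fixed points of all the $T_\tau$ lie in one open ball of $\mathfrak B$ centred at $0$.

*Step 3: the degree.* Suppose $F=\theta T_0(F)$ with $\theta\in[0,1]$. Then $\omega_u^n=e^{\theta\Lambda u+c}\omega_0^n$ for a constant $c$, and the maximum principle gives $F=0$. So $\mathrm{Id}-T_0$ has Leray–Schauder degree $1$ on the ball.

By Step 2 and homotopy invariance, $\mathrm{Id}-T_1$ also has degree $1$. A fixed point of $T_1$ gives $u^\varepsilon$, and Step 2 gives the stated bounds. ∎

### 4.3 A criterion in terms of rays

**Lemma 4.3.** *Let $K_1,K_2,\dots$ be convex hulls of finite subsets of $\mathcal C_\infty$, and suppose that every $Z_{K_k}$ is unbounded. After passing to a subsequence, there are a normalised ray $\ell$ and nondecreasing functions $Q_k\to Q_\ell$ in $L^1$ such that*
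$$M_\alpha^\infty(\ell)+\liminf_kN_{K_k}(Q_k)\le0.$$

*Proof.* We use the usual construction of a destabilising ray, as in [BBJ, CC]. Choose $u^k\in Z_{K_k}$ with $t_k=d_1(0,u^k)\ge k$. Let $(\ell^k_t)_{0\le t\le t_k}$ be the unit speed geodesic from $0$ to $u^k$, and put $Q_k=Q_{\ell^k_1}=Q_{u^k}/t_k$. By convexity,
$$M_\alpha(\ell^k_t)\le t/t_k-t\,N_{K_k}(Q_k)\le1.$$
By (F3) and the Arzelà–Ascoli theorem, a subsequence of the $\ell^k$ converges locally uniformly in $t$. By (F1) the limit is a normalised ray $\ell$. By Lemma 3.1(b), $Q_k\to Q_\ell$ in $L^1$. Lower semicontinuity gives $M_\alpha(\ell_t)\le-t\liminf_k N_{K_k}(Q_k)$ for all $t$. ∎

**Theorem 4.4.** *Let $1\le p\le\infty$ and let $G\subset\mathcal C_p$ be nonempty and convex. If $M_\alpha^\infty(\ell)+N_G(Q_\ell)\ge0$ for every normalised ray $\ell$, then*
$$\inf_{\omega,\ g\in G}\|\sigma(\omega)-g\|_p=0.$$

*Proof.* Fix $\varepsilon\in(0,1]$ and put $e(x)=x-\frac12$. Let $(g_i)$ be a dense sequence in $G$. Since $\mathcal C_\infty$ is dense in $\mathcal C_p$, we may choose $g_{i,k}\in\mathcal C_\infty$ with $\|g_{i,k}-g_i\|_p\le\varepsilon/k$. Let $K_k$ be the convex hull of $\{g_{i,k}+\varepsilon e:i\le k\}$.

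Suppose that every $Z_{K_k}$ is unbounded, and take $\ell$ and $Q_k$ from Lemma 4.3. Lower semicontinuity of the pairing gives both steps in
$$\liminf_kN_{K_k}(Q_k)\ge\sup_i\langle g_i,Q_\ell\rangle+\varepsilon\langle e,Q_\ell\rangle=N_G(Q_\ell)+\varepsilon\langle e,Q_\ell\rangle.$$
Since $Q_\ell$ is nonconstant, $\langle e,Q_\ell\rangle>0$. Hence $M_\alpha^\infty(\ell)+N_G(Q_\ell)<0$, contrary to the hypothesis.

So some $Z_{K_k}$ is bounded. Proposition 4.2 and Lemma 4.1 give a smooth metric $\omega$ whose profile is within $\varepsilon$ of $K_k$ in the sup norm. Since $G$ is convex, every element of $K_k$ is within $2\varepsilon$ of $G$ in $L^p$. Let $\varepsilon\to0$. ∎

## 5. From rays to test configurations

### 5.1 Non-Archimedean results used

Let $X^{\rm an}$ be the Berkovich space of $X$ for the trivial absolute value, and let $v_{\rm triv}$ be the trivial valuation. For $v\in X^{\rm an}$, let $\tilde v$ be its $\mathbb C^*$-invariant extension to $X\times\mathbb A^1$ that takes the value $1$ on the coordinate of $\mathbb A^1$. Let $A:X^{\rm an}\to[0,\infty]$ be the log discrepancy, so that $A(v_{\rm triv})=0$.

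**(N1)** [BHJ, BJ1, BJ2] Test configurations are identified with a set $\mathcal H^{\rm na}$ of continuous psh functions on $X^{\rm an}$, which is stable under adding rational constants. Semiample test configurations also define elements of $\mathcal H^{\rm na}$. Each $\varphi$ in the finite energy space $\mathcal E^{1,\rm na}$ is the limit of a decreasing sequence in $\mathcal H^{\rm na}$, and $\sup\varphi=\varphi(v_{\rm triv})$.

The energy $E$ is increasing and continuous along decreasing sequences. It satisfies (2.2) with the Monge–Ampère probability measures $\mathrm{MA}(\varphi)$. These measures vary weakly continuously under uniform convergence.

The twisted Mabuchi functional is
$$M_\alpha^{\rm na}=\mathrm{Ent}^{\rm na}+R_\alpha^{\rm na},\qquad\mathrm{Ent}^{\rm na}(\varphi)=\int A\,\mathrm{MA}(\varphi).$$
Here $R^{\rm na}_\alpha$ is finite and strongly continuous. In particular, $R_\alpha^{\rm na}(\varphi_j)\to R_\alpha^{\rm na}(\varphi)$ if $\varphi_j\ge\varphi$ and $E(\varphi_j)\to E(\varphi)$.

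**(N2)** [BHJ] For a test configuration, $M_\alpha^{\rm na}\le\mathrm{DF}_\alpha$ and $\lambda_{\max}-\bar\lambda\le n\|\mathcal X\|_m$. Normalised base change of degree $d$ multiplies $M^{\rm na}_\alpha$, $Q_{\mathcal X}$ and $\|\mathcal X\|_m$ by $d$. For sufficiently divisible $d$, the new test configuration has $M_\alpha^{\rm na}=\mathrm{DF}_\alpha$. Consequently $\mathrm{DF}_\alpha$ may be replaced by $M_\alpha^{\rm na}$ in Theorems A and B.

**(N3)** [BJ1, BJ2] Let $\mathcal Y$ be a smooth $\mathbb C^*$-equivariant model, projective over $\mathbb A^1$ and dominating $X\times\mathbb A^1$, whose central fibre has simple normal crossing support. A $\mathbb Q$-divisor $D$ supported on $\mathcal Y_0$ defines a continuous function $f_D(v)=\tilde v(D)$. Every element of $\mathcal H^{\rm na}$ has this form on some such $\mathcal Y$.

Let $p_{\mathcal Y}$ be the retraction of $X^{\rm an}$ onto the dual complex of $\mathcal Y_0$. Then $f_D\circ p_{\mathcal Y}=f_D$, and $\psi\le\psi\circ p_{\mathcal Y}$ for every psh function $\psi$. The function $A\circ p_{\mathcal Y}$ is of the form $f_D$ and is at most $A$. For divisorial $v$, the difference $A(v)-A(p_{\mathcal Y}v)$ is the log discrepancy of $\tilde v$ with respect to $(\mathcal Y,\mathcal Y_{0,\rm red})$.

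**(N4)** [BJ1, Li2]; see also [BJ3]. The psh envelope $P(f_D)$ is continuous, and $\mathrm{MA}(P(f_D))$ is carried by $\{P(f_D)=f_D\}$. This measure is supported on the valuations given by those components of $\mathcal Y_0$ that are not contained in the relative augmented base locus $\mathbf B_+(L+D)\subset\mathcal Y_0$.

Take $r$ sufficiently divisible, put $B=r(L+D)$, and let $\mathfrak a_m$ be the base ideal of $mB$ on $\mathcal Y$. Then the functions
$$\chi_m(v)=f_D(v)-\tilde v(\mathfrak a_m)/(rm)$$
belong to $\mathcal H^{\rm na}$ and converge uniformly to $P(f_D)$ as $m\to\infty$ through sufficiently divisible integers.

**(N5)** Each $\varphi\in\mathcal E^{1,\rm na}$ determines a ray $\ell^\varphi$, increasing in $\varphi$, with $E(\ell^\varphi_t)=tE(\varphi)$ and $\sup_X\ell_t^\varphi=t\sup\varphi$ [BBJ]. Every ray with finite K-energy slope has this form [Li1]. By (F3), finiteness of the slope does not depend on the twist.

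One has $M_\alpha^\infty(\ell^\varphi)=M_\alpha^{\rm na}(\varphi)$. This is [BJ3, Theorem C] together with the slope formula of [Li1] for the twisting term, which is linear in $\alpha$. If $\varphi$ corresponds to a test configuration $\mathcal X$, then $Q_{\ell^\varphi}=Q_{\mathcal X}$ [Hi1].

### 5.2 Approximation with control of the weights

The following lemma and the strategy of its proof are due to Trusiani and Boucksom [Tru]. We include a proof of the form we need.

**Lemma 5.1.** *In the notation of* (N4),
$$\limsup_m\mathrm{Ent}^{\rm na}(\chi_m)\le\int A\circ p_{\mathcal Y}\ \mathrm{MA}(P(f_D)).$$

*Proof.* Let $H$ be very ample on $\mathcal Y$ and put $W=K_{\mathcal Y}+(n+2)H$. Fix $k\geq1$ such that the base ideal $\mathfrak c$ of $kB-W$ is cosupported in $\mathbf B_+(B)$.

For $m>k$, let $\mathcal J_m=\mathcal J(\mathfrak a_m^{1-k/m})$ be the multiplier ideal. By Nadel vanishing and Castelnuovo–Mumford regularity over $\mathbb A^1$ (see [Laz, §9.4]), the sheaf $\mathcal O(W+(m-k)B)\otimes\mathcal J_m$ is globally generated. Multiplying sections gives
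$$\mathfrak c\cdot\mathcal J_m\subset\mathfrak a_m.\tag{5.1}$$

Write $A_{\mathcal Y}$ for log discrepancy over $\mathcal Y$, and let $z_0,\dots,z_n$ be local coordinates. We claim that $\partial h/\partial z_l\in\mathcal J_m$ for every $h\in\mathfrak a_m$. Indeed, for any prime divisor $F$ over the chart, pulling back $dh\wedge\bigwedge_{i\ne l}dz_i$ shows that
$$\operatorname{ord}_F(\partial h/\partial z_l)+A_{\mathcal Y}(F)\ge\operatorname{ord}_F\mathfrak a_m.$$
The left side is positive, so it is strictly greater than $(1-k/m)\operatorname{ord}_F\mathfrak a_m$. This proves the claim.

The measure $\mathrm{MA}(\chi_m)$ is carried by finitely many valuations $v$ with $\tilde v=\operatorname{ord}_F/\operatorname{ord}_F(\mathcal Y_0)$. Here $F$ is a component of the central fibre of the normalised blow-up of $\mathfrak a_m$, on which the moving part of $|mB|$ defines a generically finite map. We show that at each such $v$,
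$$A(v)-A(p_{\mathcal Y}v)\le(n+1)\,\tilde v(\mathfrak c).\tag{5.2}$$

Put $a=\operatorname{ord}_F\mathfrak a_m$. If $a=0$, then $F$ is a component of $\mathcal Y_0$ and the left side vanishes.

Suppose that $a>0$, and work near the image in $\mathcal Y$ of a general point of $F$. There are $h_0,\dots,h_n\in\mathfrak a_m$, each of order $a$ along $F$, such that the ratios $h_1/h_0,\dots,h_n/h_0$ are algebraically independent on $F$. The form
$$dh_0\wedge\dots\wedge dh_n=h_0^n\,dh_0\wedge d(h_1/h_0)\wedge\dots\wedge d(h_n/h_0)$$
then has order exactly $(n+1)a-1$ along $F$. Therefore
$$\operatorname{ord}_F\det(\partial h_i/\partial z_l)=(n+1)a-A_{\mathcal Y}(F).$$
Some entry of this matrix has order at most $a-A_{\mathcal Y}(F)/(n+1)$. That entry lies in $\mathcal J_m$, so (5.1) gives $A_{\mathcal Y}(F)\le(n+1)\operatorname{ord}_F\mathfrak c$. By (N3), this implies (5.2).

Now integrate (5.2) against $\mathrm{MA}(\chi_m)$ and let $m\to\infty$. The functions $A\circ p_{\mathcal Y}$ and $v\mapsto\tilde v(\mathfrak c)$ are continuous. By (N4), the second vanishes on the support of $\mathrm{MA}(P(f_D))$. The lemma follows. ∎

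Approximation in energy alone controls $Q_{\mathcal X}$ only in $L^1$. The next proposition controls all the pairings $\langle g,Q_{\mathcal X}\rangle$ at once.

**Proposition 5.2.** *Let $\ell$ be a normalised ray with $M_\alpha^\infty(\ell)<\infty$, and put $c=\sup Q_\ell>0$. For every $\varepsilon>0$ there is a test configuration $\mathcal X$ such that*
$$M_\alpha^{\rm na}(\mathcal X)\le M_\alpha^\infty(\ell)+\varepsilon,\qquad\|\mathcal X\|_m\ge\frac c{2n},$$
$$\langle g,Q_{\mathcal X}\rangle\le(1+\varepsilon)\langle g,Q_\ell\rangle\quad\text{for all }g\in\mathcal C_1.$$

*Proof.* By (N5), $\ell=\ell^\varphi$ with $E(\varphi)=0$ and $\mathrm{Ent}^{\rm na}(\varphi)<\infty$. By Lemma 3.1(c), $\sup\varphi=c$.

*Step 1: approximation from above.* We claim that for each $\eta>0$ there is $\chi\in\mathcal H^{\rm na}$ with
$$\varphi\le\chi\le c+\eta,\qquad E(\chi)\le\eta,\qquad\mathrm{Ent}^{\rm na}(\chi)\le\mathrm{Ent}^{\rm na}(\varphi)+\eta.\tag{5.3}$$

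Take $\varphi_j\in\mathcal H^{\rm na}$ decreasing to $\varphi$. Let $p_j$ be the retraction associated with a model as in (N3) on which $\varphi_j$ is defined. Fix a rational number $\delta>0$. Following [DZ], put
$$\psi_j=P(\varphi_j+\delta A\circ p_j).$$
Then $\varphi_j\le\psi_j\le\varphi_j+\delta A$. Evaluating at $v_{\rm triv}$ gives $\sup\psi_j=\sup\varphi_j\to c$.

Since $\psi_{j+1}\le\varphi_j+\delta A$, (N3) gives
$$\psi_{j+1}\le\psi_{j+1}\circ p_j\le\varphi_j+\delta A\circ p_j.$$
Thus $\psi_{j+1}\le\psi_j$. The limit $\psi$ satisfies $\psi\ge\varphi$. It also satisfies $\psi\le\varphi+\delta A$ on $\{A<\infty\}$, a set that carries $\mathrm{MA}(\varphi)$. By (2.2),
$$\lim_jE(\psi_j)=E(\psi)\le\int(\psi-\varphi)\,\mathrm{MA}(\varphi)\le\delta\,\mathrm{Ent}^{\rm na}(\varphi).$$
On the other hand, (N4), (2.2) and $E(\varphi_j)\ge0$ give
$$\delta\int A\circ p_j\,\mathrm{MA}(\psi_j)=\int(\psi_j-\varphi_j)\,\mathrm{MA}(\psi_j)\le E(\psi_j)-E(\varphi_j)\le E(\psi_j).$$
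Hence $\limsup_j\int A\circ p_j\,\mathrm{MA}(\psi_j)\le\mathrm{Ent}^{\rm na}(\varphi)$.

Choose $\delta$ small, and then $j$ large. Approximate $\psi_j$ uniformly using (N4) and Lemma 5.1. Add a small rational constant so that the approximation lies above $\psi_j$. This gives (5.3).

*Step 2: comparison of weights.* Let $\mathcal X$ correspond to $\chi$. For small $\eta$, (N1) and (N5) give the required bound on $M_\alpha^{\rm na}(\mathcal X)$. Write $Q=Q_\ell$ and $Q'=Q_{\mathcal X}$. By (N5) and Lemma 3.1,
$$Q\le Q'\le c+\eta,\qquad0=\int Q\le\int Q'\le\eta.$$
So $\lambda_{\max}-\bar\lambda\ge c-\eta$. For $\eta\le c/2$, (N2) gives the bound on $\|\mathcal X\|_m$. The same inequalities give, in the notation of (2.1),
$$\Phi_{Q'}(x)-\Phi_Q(x)\le\min\big\{x\eta,\ (1-x)(c-Q(x)+\eta)\big\}.\tag{5.4}$$

The function $\Phi_Q$ is concave, vanishes at $0$ and $1$, and is not identically zero. Hence $\Phi_Q(x)\ge\kappa x(1-x)$ for some $\kappa>0$. Choose $x_0\in[\frac12,1)$ with $c-Q(x_0)\le\varepsilon\kappa/4$, and take $\eta\le\varepsilon\kappa\min\{1-x_0,\frac14\}$.

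Use the first bound in (5.4) for $x\le x_0$ and the second for $x\ge x_0$. In both cases $\Phi_{Q'}(x)-\Phi_Q(x)\le\varepsilon\kappa x(1-x)$. Therefore $\Phi_{Q'}\le(1+\varepsilon)\Phi_Q$, and (2.1) completes the proof. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By Proposition 3.2, (N5) and (N2), every metric $\omega$ and every test configuration satisfy
$$\mathrm{DF}_\alpha(\mathcal X)+\int_0^1\sigma(\omega)\,Q_{\mathcal X}\ge0.\tag{6.1}$$
Since $Q_{\mathcal X}$ is bounded, (a) implies (b).

Assume (b). By (N2) it also holds with $M_\alpha^{\rm na}$ in place of $\mathrm{DF}_\alpha$. Let $\ell$ be a normalised ray for which $M_\alpha^\infty(\ell)$ and $N_G(Q_\ell)$ are finite. Proposition 5.2 gives
$$0\le M_\alpha^\infty(\ell)+\varepsilon+(1+\varepsilon)N_G(Q_\ell)\qquad\text{for all }\varepsilon>0.$$
So $M_\alpha^\infty(\ell)+N_G(Q_\ell)\ge0$. This is also true if either term is $+\infty$. Theorem 4.4 now gives (a).

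The description of the closure is the case where $G$ is a single point. ∎

**Proof of Theorem B.** By (N2) and Proposition 5.2, every normalised ray satisfies
$$M_\alpha^\infty(\ell)+\langle g,Q_\ell\rangle\ge\frac{\delta}{2n}\sup Q_\ell>0.$$
Lemma 4.3, with $K_k=\{g\}$ for all $k$, shows that $Z_{\{g\}}$ is bounded. Take $u^\varepsilon$ from Proposition 4.2. Along a sequence $\varepsilon\to0$, these potentials converge in $C^3$, and weakly in every $W^{4,r}$, to some $u\in\mathcal U$.

Scalar curvature is affine in the fourth derivatives of the potential, with coefficients that depend continuously on its 3-jet. So $s_\alpha(\omega_{u^\varepsilon})\to s_\alpha(\omega_u)$ weakly. On the other hand, $f_\varepsilon(u^\varepsilon)\to f_0(u)$ uniformly. Hence $s_\alpha(\omega_u)=f_0(u)$, which is continuous and has profile $g$.

If $g=0$, we may take $f_\varepsilon=0$ in Lemma 4.1. Then $u^\varepsilon$ is itself a smooth solution. ∎

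**Proof of Corollary C.** Let $\rho(g)$ be one of $\|g\|_p$, $g(1)$ and $-g(0)$. On $\mathcal C_\infty$, each of these is nonnegative, convex, positively homogeneous and $1$-Lipschitz for the sup norm. For $a>0$ put $G_a=\{g\in\mathcal C_\infty:\rho(g)\le a\}$, so that $N_{G_a}=aN_{G_1}$.

Apply Theorem A to $G_a\subset\mathcal C_\infty$. If $a>\inf_\omega\rho(\sigma(\omega))$, then (a) holds. Conversely, (a) implies $\inf_\omega\rho(\sigma(\omega))\le a$. Hence
$$\inf_\omega\rho(\sigma(\omega))=\inf\{a>0:\ \mathrm{DF}_\alpha(\mathcal X)+aN_{G_1}(Q_{\mathcal X})\ge0\text{ for all }\mathcal X\}.$$
By (6.1), test configurations with constant $Q_{\mathcal X}$ impose no condition. It remains to compute $N_{G_1}(Q)$ for $Q=Q_{\mathcal X}$.

For $\rho=\|\cdot\|_p$, duality gives
$$\min_c\|Q-c\|_q=\sup\Big\{\int hQ:\ h\text{ bounded},\ \int h=0,\ \|h\|_p\le1\Big\}.$$
By the Hardy–Littlewood inequality we may restrict to nondecreasing $h$. Such an $h$ is a bounded almost-everywhere limit of elements of $G_1$. So the supremum equals $N_{G_1}(Q)$, which proves (C1).

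For $\rho(g)=g(1)$, the elements of $G_1$ are the functions $1-h$, where $h$ is a continuous nonincreasing probability density. Concentrating $h$ near $0$ gives $N_{G_1}(Q)=\bar\lambda-\lambda_{\min}$. This proves (C2). The proof of (C3) is symmetric. ∎

**Proof of Corollary D.** Part (i) is Theorem A with $G=\{0\}$, for $p=\infty$ and for $p=1$.

In (ii), the implication 1 ⇒ 2 is immediate, and 3 ⇒ 1 is Theorem B with $g=0$.

For 2 ⇒ 3 we use Dervan's perturbation of the twist. Put $a=|\min_X s_\alpha(\omega)|$, and choose $\kappa>na$ with $\alpha'=\alpha-\kappa\omega\ge0$. Then $s_{\alpha'}(\omega)=s_\alpha(\omega)$ and $\mathrm{DF}_{\alpha'}=\mathrm{DF}_\alpha-\kappa\|\cdot\|_m$. Since $\sigma(\omega)+a$ is nonnegative with integral $a$, inequality (6.1) for $\alpha'$ and (N2) give
$$\mathrm{DF}_{\alpha'}(\mathcal X)\ge-a(\lambda_{\max}-\bar\lambda)\ge-na\|\mathcal X\|_m.$$
Thus $\mathrm{DF}_\alpha\ge(\kappa-na)\|\cdot\|_m$. ∎
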